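# Positive scalar curvature on bundles of simply connected manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Gromov–Lawson–Stolz theorem to fibre bundles. A spin bundle with closed simply connected fibres of dimension $d\ge22$, over a finite complex of dimension at most $d-14$, has a fibrewise metric of positive scalar curvature if and only if its family index vanishes. For oriented bundles with non-spin fibres there is no obstruction, in a similar range. In every dimension $d\ge 6$, we determine which orientation-preserving diffeomorphisms of a simply connected spin manifold act trivially on its space of positive scalar curvature metrics.

## 1. Introduction

Throughout, $B$ is a finite connected CW complex and $E\to B$ is a smooth bundle with closed $d$-dimensional fibre $M$. Write $\mathcal R^+(M)$ for the space of metrics of positive scalar curvature (psc), and $\mathcal R^+(E/B)\to B$ for the bundle with fibres $\mathcal R^+(E_b)$. A *fibrewise psc metric* is a section of this bundle. We call $E$ oriented, or spin, if its vertical tangent bundle is given such a structure.

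A spin bundle has a family index $\alpha(E)\in KO^{-d}(B)$, which vanishes if there is a fibrewise psc metric [Hi]. Suppose $M$ is simply connected and $d\ge5$. When $B$ is a point, $\alpha$ is the only obstruction in the spin case (Stolz [St1]), and there is none in the non-spin case (Gromov–Lawson [GL]). We ask whether the same holds for families. Over spheres, this asks whether index theory detects everything that $\mathrm{Diff}(M)$ produces in $\pi_*\mathcal R^+(M)$.

### Previous results

The obstruction is often nonzero [Hi, HSS, BERW]. To my knowledge, the best results towards its sufficiency are the following.

* Botvinnik, Hanke, Schick and Walsh [BHSW] construct fibrewise psc metrics from suitable fibrewise Morse functions.
* Ebert and Randal-Williams [ER2, Theorems E, F] treat manifolds $W$ with $(W,\partial W)$ 2-connected. They show that the action of $\mathrm{Diff}_\partial(W)$ factors through a Madsen–Tillmann spectrum. They deduce that the orbit map has finite image on homotopy groups if $W$ is simply connected with trivial rational Pontryagin classes.
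* Frenck [Fr] shows that the action of a diffeomorphism $f$ depends only on the bordism class of its mapping torus $T_f$. It follows that $\alpha(T_f)$ is the only obstruction to a trivial action for simply connected spin manifolds of dimension 6 or 7, and for spheres.
* Li [Li] proves that a multiple of a certain $\mathbb{OP}^2$-bundle over $S^8$ with vanishing index has a fibrewise psc metric.

### New results

**Theorem A.**

1. *Let $d\ge22$ and $\dim B\le d-14$. Let $E,E'$ be spin bundles over $B$ with simply connected $d$-dimensional fibres. If $\alpha(E)=\alpha(E')$, then $\mathcal R^+(E/B)$ and $\mathcal R^+(E'/B)$ are fibre homotopy equivalent. In particular, $E$ has a fibrewise psc metric if and only if $\alpha(E)=0$, and then $\mathcal R^+(E/B)\simeq B\times\mathcal R^+(S^d)$ over $B$.*
2. *Let $d\ge14$ and $\dim B\le d-6$. If $E$ is oriented with simply connected non-spin fibre $M$, then $\mathcal R^+(E/B)\simeq B\times\mathcal R^+(M)$ over $B$. In particular, $E$ has a fibrewise psc metric.*

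The theorem is integral, and it needs no section or trivial subbundle of $E$.

**Corollary B.** *Let $M^d$ be closed and simply connected, and let $g\in\mathcal R^+(M)$.*

1. *Let $M$ be spin, $d\ge22$ and $0\le k\le d-15$. Let $f$ be an element of $\pi_k$ of the group of spin diffeomorphisms, with associated bundle $E_f\to S^{k+1}$. Then $f^*g$ is trivial in $\pi_k(\mathcal R^+(M),g)$ if and only if the total space $E_f$ has zero $\alpha$-invariant in $KO_{d+k+1}$.*
2. *If $M$ is not spin, $d\ge14$ and $0\le k\le d-7$, then the orbit map $\pi_k\mathrm{Diff}^+(M)\to\pi_k(\mathcal R^+(M),g)$ is trivial.*

For a single diffeomorphism we settle the spin case in all dimensions $d\ge6$.

**Theorem C.** *Let $M$ be a closed simply connected spin manifold of dimension $d\ge6$ with $\mathcal R^+(M)\neq\emptyset$. For an orientation-preserving diffeomorphism $f$ of $M$, the following are equivalent:*

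1. *$\alpha(T_f)=0$;*
2. *$f^*\colon\mathcal R^+(M)\to\mathcal R^+(M)$ is homotopic to the identity;*
3. *$f^*g$ is concordant to $g$ for some $g\in\mathcal R^+(M)$.*

Thus concordance implies isotopy for the pairs $(g,f^*g)$. I do not know whether the bound on $\dim B$ in Theorem A can be removed.

### Method

The starting point is the idea of Ebert and Wiemeler [EW]: the projective-plane bundles in Stolz's theorem, and products with psc manifolds, carry *stable* psc metrics. Such pieces can be cut out and pasted in without changing the homotopy type of the space of psc metrics. They used this to prove the case $B=\mathrm{pt}$ of Theorem A, with better bounds on $d$.

We apply this idea in the psc cobordism category of [ER2]. Two further ingredients are needed.

* Section 3 extends that theory to closed fibres with arbitrary $\pi_2$. This removes, in our setting, the 2-connectivity hypothesis discussed after [ER2, Theorem E].
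* Bundles define classes in a Madsen–Tillmann spectrum, whereas Stolz's theorem concerns $M\mathrm{Spin}$. Section 5 shows that, in a range, the difference is absorbed by products with one psc manifold of Euler characteristic 1.

A rational use of the identity $\chi(\mathbb{HP}^2)-\chi(S^8)=1$, and of the loops of Section 6, appears in [Li].

## 2. Background

Let $\Gamma$ be $\mathrm{Spin}$ or $SO$, and let $d\ge6$. Call a $\Gamma$-manifold *good* if it is simply connected (so nonempty and connected) and, when $\Gamma=SO$, is not spin. Equivalently, its map to $B\Gamma$ is 2-connected.

### Stable metrics

Metrics are always cylindrical near boundaries. Let $W\colon N_0\rightsquigarrow N_1$ be a cobordism. A metric $h\in\mathcal R^+(W)_{g_0,g_1}$ is *right stable* if
$$h\cup-\colon\mathcal R^+(V)_{g_1,g_2}\to\mathcal R^+(W\cup V)_{g_0,g_2}$$
is a weak equivalence for all $V\colon N_1\rightsquigarrow N_2$ and all $g_2$. *Left stable* is the mirror notion, and *stable* means both. We use three known facts.

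**(S1)** Cylinder metrics are stable. Right stability is preserved along paths in $\mathcal R^+(W)$, with the boundary values allowed to move [ER2, §2.3]. If $h$ is right stable, then $h\cup k$ is right stable if and only if $k$ is.

**(S2)** (Chernysh; see [EF] and [ER2, §2.2].) Let $Y\times D^q$, $q\ge3$, be a tube around a compact neat submanifold $Y$. Fix a psc metric $g_Y+g_{\rm tor}$ on it, where $g_{\rm tor}$ is a torpedo metric, and fix a compatible boundary condition. The inclusion of the psc metrics having this form near the tube into all psc metrics is a weak equivalence.

**(S3)** [ER1, Theorems D, E] Let $\dim W\ge6$. If $(W,N_1)$ is 2-connected, every $g_0\in\mathcal R^+(N_0)$ extends to a right stable metric on $W$. If $(W,N_0)$ is also 2-connected, right and left stability are equivalent.

**Lemma 2.1.** *Let $W^d\colon N_0\rightsquigarrow N_1$ be a $\Gamma$-cobordism with $W$ and $N_1$ good. Every $g_0\in\mathcal R^+(N_0)$ extends to a right stable metric on $W$. If $N_0$ is also good, right and left stability are equivalent.*

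*Proof.* The kernel of $w_2\colon\pi_2W\to\mathbb Z/2$ is generated by finitely many disjoint embedded spheres with trivial normal bundles. Surgery on them gives a simply connected $W'$ on whose $\pi_2$ the class $w_2$ is injective. So $W'$ is 2-connected relative to each good end.

These surgeries and their inverses have codimension at least 3. By (S2), they identify the spaces of psc metrics on $W$ and $W'$ up to weak equivalence, compatibly with all gluing maps. Now apply (S3) to $W'$. ∎

### Cobordism categories

Let $\mathcal C$ be the cobordism category of $d$-dimensional $\Gamma$-manifolds, and $\mathcal P$ its version with psc metrics [ER2]. We regard both as $\infty$-categories and write $|\cdot|$ for classifying spaces. On mapping spaces, $\mathcal P\to\mathcal C$ has fibre $\mathcal R^+(W)_{g_0,g_1}$ over $W$. We need the following subcategories.

* $\mathcal C^r\subset\mathcal C$ has as morphisms the $W$ with $(W,N_1)$ 1-connected. The subcategory $\mathcal P^r\subset\mathcal P$ consists of the right stable metrics on these. Its mirror image is $\mathcal P^l$.
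* $\mathcal C^g\subset\mathcal C^r$ and $\mathcal P^g\subset\mathcal P^r$ are the full subcategories on the good objects. By Lemma 2.1, $\mathcal P^g$ is also the full subcategory of $\mathcal P^l$ on the good objects.

In the notation of [ER2], $\mathcal C^g=\mathcal C^{1,1}$, $\mathcal P^r=\mathcal P^{1,\rm rst}$ and $\mathcal P^g=\mathcal P^{1,1,\rm rst}$. We use three more known facts.

**(C1)** [GMTW, Ng] For every tangential structure $\theta$, the Pontryagin–Thom construction is an equivalence of infinite loop spaces $|\mathcal C_\theta|\simeq\Omega^{\infty-1}MT\theta$. The sum on the left is disjoint union.

**(C2)** ([GR1, Theorems 3.1, 4.1], in the form used in [ER2].) In dimensions at least 6, the subcategory $\mathcal C^2_\theta$ of cobordisms with $(W,N_1)$ 2-connected satisfies $|\mathcal C^2_\theta|\simeq|\mathcal C_\theta|$. Also $|\mathcal C^g|\simeq|\mathcal C|$.

**(C3)** [ER2, Theorem D, with $\kappa=l=1$] The map $|\mathcal P^g|\to|\mathcal P^r|$ is an equivalence. By reversing cobordisms, so is $|\mathcal P^g|\to|\mathcal P^l|$.

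Write $MT(m)$ for the Thom spectrum of $-\gamma_m$ over $B\Gamma(m)$. A $\Gamma$-bundle $E\to B$ gives a map $B\to\mathcal C(\emptyset,\emptyset)\to\Omega|\mathcal C|$, that is, a class $[E]\in MT(d)^0(B)$.

Call a class in $MT(d)^0(B)$ *liftable* if it lies in the image of $[B,\Omega|\mathcal P^r|]$, with loops based at $\emptyset$. The liftable classes form a subgroup.

## 3. Bundles with closed fibres

**Proposition 3.1.** *Let $d\ge6$, and let $E,E'$ be $\Gamma$-bundles over $B$ with good fibres. If $[E]-[E']$ is liftable, then $\mathcal R^+(E/B)$ and $\mathcal R^+(E'/B)$ are fibre homotopy equivalent.*

*Proof.* **Step 1: a universal fibration.** Let $\mathrm{Tw}(\mathcal C)\to\mathcal C^{op}\times\mathcal C$ be the twisted arrow category, the left fibration that classifies mapping spaces. Put
$$\mathcal T=\mathrm{Tw}(\mathcal C)\times_{\mathcal C^{op}\times\mathcal C}\big((\mathcal P^r)^{op}\times\mathcal P^l\big).$$
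An object of $\mathcal T$ is a cobordism $W$ with psc metrics $g_0,g_1$ on its two ends. A morphism attaches a cobordism with a right stable metric at the incoming end, and one with a left stable metric at the outgoing end.

Replacing $\mathcal C$ by $\mathcal P$ in this formula gives a left fibration over $\mathcal T$ with fibres $\mathcal R^+(W)_{g_0,g_1}$. Its transport maps are equivalences, by the definition of stability. It is therefore pulled back from a fibration $\mathcal R\to|\mathcal T|$.

The bundle $E$ gives a map $e\colon B\to\mathcal C(\emptyset,\emptyset)\to|\mathcal T|$, and $e^*\mathcal R\simeq\mathcal R^+(E/B)$. Define $e'$ in the same way. Spaces of psc metrics have the homotopy type of CW complexes, so it suffices to prove $e\simeq e'$.

**Step 2: the good part of $\mathcal T$.** Define $\mathcal T^g$ like $\mathcal T$, using $\mathcal C^g$ and two copies of $\mathcal P^g$. The map $|\mathrm{Tw}(\mathcal C)|\to|\mathcal C|\times|\mathcal C|$ is equivalent to the diagonal. So there are maps
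$$|\mathcal T^g|\xrightarrow{\ j\ }|\mathcal T|\xrightarrow{\ q\ }\Pi:=|\mathcal P^r|\times^h_{|\mathcal C|}|\mathcal P^l|.$$
We claim that $qj$ is an equivalence.

Right stability and the last sentence of (S1) say that every morphism of $\mathcal P^r$ is cocartesian over $\mathcal C^r$. Lemma 2.1 supplies lifts of the morphisms of $\mathcal C^g$. Hence $\mathcal P^g\to\mathcal C^g$ is a left fibration. By symmetry it is also a right fibration.

It is therefore pulled back from $|\mathcal P^g|\to|\mathcal C^g|$, and its base changes commute with $|\cdot|$. This gives
$$|\mathcal T^g|\simeq|\mathcal P^g|\times^h_{|\mathcal C^g|}|\mathcal P^g|,$$
and (C2) and (C3) prove the claim.

The map $qe$ is $[E]$ followed by the fibre inclusion $\Omega|\mathcal C|\to\Pi$. Since $[E]-[E']$ is liftable, $qe\simeq qe'$. It remains to show that $e$, and likewise $e'$, factors through $j$ up to homotopy.

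**Step 3: the ways of cutting a fibre are contractible.** Let $\mathcal J$ be the set of triples $(U,A,A')$ of the following kind. The set $U\subset B$ is open and nonempty. The subsets $A,A'\subset E|_U$ are disjoint subbundles, constant in some trivialisation, whose fibres are compact codimension-zero submanifolds with good boundary.

Put $(U,A,A')\le(U_1,A_1,A_1')$ if $U\subset U_1$ and, over $U$, either $(A_1,A_1')=(A,A')$, or $A_1\subset\operatorname{int}A$ and $A_1'\subset\operatorname{int}A'$. A chain in $\mathcal J$ cuts each fibre along simply connected hypersurfaces. By van Kampen's theorem, all the resulting pieces are good.

Fix $b\in B$, and let $\mathcal J_b$ be the subposet where $b\in U$. We show that $\mathcal J_b$ is weakly contractible. Triangulate $E_b$. General position gives two facts about a good open set $O\subset E_b$.

* Every compact polyhedron of dimension at most 2 in $O$ lies in a simply connected one, on which $w_2(E_b)\ne0$ if $\Gamma=SO$. To obtain it, add a 2-sphere, then arcs, then discs. Call such polyhedra good.
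* Removing a compact polyhedron of dimension at most 2 leaves $O$ good.

Let $I\subset\mathcal J_b$ be a finite subposet, with elements $i=(U_i,A_i,A_i')$. In $E_b$, choose good polyhedra $K_i\subset\operatorname{int}A_i$ by descending induction, with $K_{i'}\subset K_i$ whenever $i\le i'$. Choose a good polyhedron $K_\infty$ containing them all. Repeat the construction in $E_b\setminus K_\infty$ to obtain $K_i'\subset\operatorname{int}A_i'$ and $K'_\infty$.

Choose disjoint smooth regular neighbourhoods $L_\infty,L'_\infty$ of $K_\infty,K'_\infty$. Inside these, choose successively thinner regular neighbourhoods $L_i\subset\operatorname{int}A_i$ and $L_i'\subset\operatorname{int}A_i'$ of $K_i$ and $K_i'$, strictly nested according to $I$. Their boundaries are good, because the polyhedra have codimension at least 4.

Extend these domains over a small neighbourhood $U_0$ of $b$ on which all the strict inclusions persist. Then
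$$(U_i,A_i,A_i')\ \ge\ (U_0,A_i,A_i')\ \le\ (U_0,L_i,L_i')\ \ge\ (U_0,L_\infty,L'_\infty)$$
is a zigzag of order-preserving maps from the inclusion of $I$ to a constant map. The case $I=\emptyset$ shows that $\mathcal J_b$ is nonempty. So $\mathcal J_b$ is weakly contractible.

Let $\widetilde{\mathcal J}$ be the topological poset of quadruples $(U,A,A',b)$ with $b\in U$. Lurie's Seifert–van Kampen theorem [Lu, Theorem A.3.1] now gives $|\widetilde{\mathcal J}|=\operatorname{hocolim}_{\mathcal J}U\simeq B$.

**Step 4: adding metrics.** Cutting
$$E_b=A_b\cup W_b\cup A'_b\colon\ \emptyset\rightsquigarrow\partial A_b\rightsquigarrow\partial A_b'\rightsquigarrow\emptyset$$
defines a functor $W\colon\widetilde{\mathcal J}\to\mathrm{Tw}(\mathcal C^g)$, together with a natural transformation $W_b\to E_b$ in $\mathrm{Tw}(\mathcal C)$. We lift both to $\mathcal T$.

Consider the functor of undercategories $\mathcal P^r_{\emptyset/}\to\mathcal C^r_{\emptyset/}$. It is fully faithful, because all morphisms of $\mathcal P^r$ are cocartesian. By Lemma 2.1, its essential image contains every $A\colon\emptyset\rightsquigarrow N$ with $A$ and $N$ good. So the diagram formed by the $A_b$ lifts to $\mathcal P^r_{\emptyset/}$. Symmetrically, the diagram formed by the $A_b'$ lifts to $\mathcal P^l_{/\emptyset}$.

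Together these lifts give a functor $\widetilde{\mathcal J}\to\mathcal T^g$, and a natural transformation in $\mathcal T$ from it to the functor $(U,A,A',b)\mapsto E_b$. Since $|\widetilde{\mathcal J}|\simeq B$, the map $e$ factors through $j$ up to homotopy. ∎

## 4. A supply of liftable classes

### Stability of connection metrics

Let a compact Lie group $G$ act isometrically on a closed manifold $(F,g_F)$ with $\operatorname{scal}(g_F)>2$. Let $W$ be a compact manifold with a principal $G$-bundle. A *datum* $\delta=(g,\omega)$ on $W$ is a metric and a connection, both cylindrical near $\partial W$.

A datum determines a connection metric $\hat\delta$ on the associated $F$-bundle $\hat W$. O'Neill's formula gives
$$\operatorname{scal}(\hat\delta)=\operatorname{scal}(g)+\operatorname{scal}(g_F)-|A|^2,$$
where $A$ is the integrability tensor [EW, §3.2]. Call $\delta$ *tame* if $\operatorname{scal}(g)>-1$ and $|A|^2<1$ everywhere. Then $\hat\delta$ is psc.

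Replacing $g$ by $\lambda g$ divides $\operatorname{scal}(g)$ by $\lambda$ and $|A|^2$ by $\lambda^2$. (We rescale collars along with metrics.) So scaling up preserves tameness, and it makes any compact family of data tame. The space of all data is convex. Hence **the space of tame data is weakly contractible**.

The next lemma extends the stability of product metrics in [EW, §5.1] to bundles and to handles of low index.

**Lemma 4.1.** *Let $W\colon N_0\rightsquigarrow N_1$ have dimension $m\ge6$, with $(W,N_1)$ 2-connected. For every tame $\delta$, the metric $\hat\delta$ is right stable.*

*Proof.* By (S1) and contractibility, the conclusion for one tame datum on a cobordism implies it for all. In particular, it holds for cylinders.

By handle trading [Wa1], $W$ is built from $N_0$ with handles of index at most $m-3$. Right stable metrics compose, so we may assume there is one handle, of index $k\le m-3$.

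Then $W$ is a regular neighbourhood of $K=C\cup(D^k\times D^{m-k})$, where $C$ is a closed collar of $N_0$. Let $W'$ be a thin smooth regular neighbourhood of the union of $N_0$ with the core disc, extended through $C$. It lies in the relative interior of $K$, and the closure of $W\setminus W'$ is a cylinder.

Choose two data on $W$.

* The datum $\delta_0$ is cylindrical near $C$. Near the handle it consists of a metric $g_{D^k}+g_{\rm tor}$ and the trivial connection.
* The datum $\delta_1$ is cylindrical near the outgoing boundary of $W'$. It agrees with $\delta_0$ near $N_0$ and near the closure of $W\setminus K$.

Scale up so that the whole segment from $\delta_0$ to $\delta_1$ is tame. A rescaled torpedo metric is again a torpedo metric.

Fix $V\colon\hat N_1\rightsquigarrow N_2$ and a psc metric $g_2$ on $N_2$. For a closed set $L$ with $N_0\subset L\subset W$, let $R_i(L)$ be the space of psc metrics on $\hat W\cup V$ that equal $\hat\delta_i$ near $\hat L$ and have boundary value $g_2$ on $N_2$. Consider the inclusions
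$$R_1(W)\xrightarrow{\ a\ }R_1(K)\xrightarrow{\ b\ }R_1(W')\xrightarrow{\ c\ }R_1(N_0).$$

The map $ba$ glues on the metric of a tame datum on a cylinder, so it is a weak equivalence. The segment from $\delta_1$ to $\delta_0$ shows that $cb$ is homotopic to
$$R_1(K)\cong R_0(K)\to R_0(C)\to R_0(N_0)=R_1(N_0).$$
The first arrow is a weak equivalence by (S2), applied to $Y=D^k\times F$. The second is one by (S1).

By the two-out-of-six property, $cba$ is a weak equivalence. This map is $\hat\delta_1\cup-$. ∎

### Two commuting transfers

From now on we use the following data.

| $\Gamma$ | $n$ | $F$ | $G$ | $X$ | $u$ |
|---|---|---|---|---|---|
| $\mathrm{Spin}$ | $8$ | $\mathbb{HP}^2$ | $PSp(3)$ | $\mathbb{HP}^2\,\sharp\,(S^3\times S^5)$ | $M\mathrm{Spin}\to ko$ |
| $SO$ | $4$ | $\mathbb{CP}^2$ | $SU(3)\rtimes\mathbb Z/2$ | $\mathbb{CP}^2\,\sharp\,(S^1\times S^3)$ | $MSO\to H\mathbb Z$ |

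Here $u$ is the usual orientation. The universal $F$-bundle over $BG$ is a $\Gamma$-bundle [St1, Fü]. The $n$-dimensional $\Gamma$-manifold $X$ satisfies
$$\chi(X)=1,$$
and by [GL] it has a metric $g_X$ with $\operatorname{scal}(g_X)>2$.

The manifold $X$ and the universal $F$-bundle have Pontryagin–Thom classes $S^0\to MT(n)$ and $\Sigma^\infty BG_+\to MT(n)$. Using the Whitney sum pairings, let $\xi$ be left multiplication by the first, and $\tau$ right multiplication by the second. We obtain a commutative square
$$\begin{array}{ccc}
MT(d-2n)\wedge BG_+&\xrightarrow{\ \xi\ }&MT(d-n)\wedge BG_+\\
{\scriptstyle\tau}\downarrow&&\downarrow{\scriptstyle\tau}\\
MT(d-n)&\xrightarrow{\ \xi\ }&MT(d).
\end{array}\tag{$*$}$$
Let $P$ be the homotopy pushout of the three corners other than $MT(d)$.

**Proposition 4.2.** *If $d-2n\ge6$, every class in the image of $P^0(B)\to MT(d)^0(B)$ is liftable.*

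*Proof.* Consider three categories of $\Gamma$-cobordisms that are 2-connected relative to their outgoing boundary:

* $\mathcal D_{XF}$, in dimension $d-2n$, with $G$-bundles and tame data;
* $\mathcal D_F$, the same in dimension $d-n$;
* $\mathcal D_X$, in dimension $d-n$, with metrics of scalar curvature greater than $-1$.

Forgetting the metrics and connections is a levelwise equivalence of nerves, by contractibility of the spaces of tame data. By (C1) and (C2), the three classifying spaces are $\Omega^{\infty-1}$ of the corresponding corners of $(*)$.

There is a square of functors
$$\begin{array}{ccc}
\mathcal D_{XF}&\xrightarrow{\ X\times-\ }&\mathcal D_F\\
\downarrow&&\downarrow\\
\mathcal D_X&\xrightarrow{\ X\times-\ }&\mathcal P^r
\end{array}$$
whose vertical arrows are $(W,\delta)\mapsto(\hat W,\hat\delta)$. The top and left functors preserve the stated inequalities. The other two land in $\mathcal P^r$ by Lemma 4.1, applied to $(F,G)$ and to $X$ with the trivial group. Both composites send $(W,\delta)$ to $(X\times\hat W,\ g_X+\hat\delta)$. So this is a commutative square of symmetric monoidal categories under disjoint union.

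After composing with $\mathcal P^r\to\mathcal C$, it realises $\Omega^{\infty-1}$ of $(*)$. To see this, fix an embedding of $X$ in a Euclidean space and an equivariant embedding of $F$ in a representation. The Pontryagin–Thom collapse for $X\times\hat W$ is then the collapse for $W$ followed by those for $X$ and $F$, in either order.

Let $\mathbf P$ be the $(-1)$-connective spectrum for which $\Omega^{\infty-1}\mathbf P$ is the union of the invertible components of $|\mathcal P^r|$. Let $P'$ be the pushout of the $(-1)$-connective covers of the three corners. The square factors $P'\to MT(d)$ through $\mathbf P$. By the five lemma, $P'\to P$ is an isomorphism on $\pi_i$ for $i\ge0$. Hence $\Omega^\infty P\to\Omega^\infty MT(d)$ factors through $\Omega^\infty\mathbf P=\Omega|\mathcal P^r|$. ∎

## 5. Proof of Theorem A

The maps $\xi$ and $\tau$ are compatible with the stabilisations $MT(m)\to\Sigma^{-m}M\Gamma$. Let $Q(m)$ be the cofibre of this stabilisation.

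**Lemma 5.1.** *For $m\ge n+6$, the cofibre $Z(m)$ of $\xi\colon Q(m-n)\to Q(m)$ is $(m-n+2)$-connected.*

*Proof.* Filter $B\Gamma$ by the spaces $B\Gamma(j)$. The pair $(B\Gamma(j),B\Gamma(j-1))$ is equivalent to the disc and sphere bundle pair of $\gamma_j$. With field coefficients, its cohomology is therefore $U_j\cdot H^*B\Gamma(j)$, where $U_j$ is the Thom class. This filters $Q(m)$ with quotients $\Sigma^{j-m}\Sigma^\infty B\Gamma(j)_+$, $j>m$.

The map $\xi$ respects these filtrations. On the cohomology of the $j$-th quotients, it is pullback along
$$\sigma\colon X\times\big(B\Gamma(j-n),B\Gamma(j-n-1)\big)\to\big(B\Gamma(j),B\Gamma(j-1)\big),$$
which classifies $TX\oplus\gamma_{j-n}$, followed by integration over $X$.

We have $\sigma^*U_j=e(TX)\times U_{j-n}$, and the Euler class $e(TX)$ has top degree on $X$. So the map is
$$U_j\cdot c\ \longmapsto\ \pm\chi(X)\,U_{j-n}\cdot c|_{B\Gamma(j-n)}.$$
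Now $\chi(X)=1$, and $B\Gamma(j-n)\to B\Gamma(j)$ is $(j-n)$-connected. Hence the $j$-th filtration quotient of $Z(m)$ has no cohomology in degrees at most $(j-m)+(j-n)$. For $j>m$ this number is at least $m-n+2$.

This holds for every field, and all the spectra are bounded below and of finite type. The lemma follows. ∎

**Lemma 5.2.** *For $d\ge1$, the sequence*
$$(M\Gamma\wedge\Sigma^nBG_+)^{-d}(B)\xrightarrow{\ \tau\ }M\Gamma^{-d}(B)\xrightarrow{\ u\ }k^{-d}(B)$$
*is exact, where $k=ko$ or $H\mathbb Z$ is the target of $u$.*

*Proof.* Let $J$ be the fibre of $u$. The transfer lifts to a map $\hat\tau\colon M\Gamma\wedge\Sigma^nBG_+\to J$ that is surjective on homotopy groups. For $\mathrm{Spin}$ this is due to Stolz and Kreck–Stolz [St1, KS], and for $SO$ to Führing [Fü, Theorem 2.1]. Since $B$ is finite, it suffices to show that $\Omega^\infty\hat\tau$ has a section after localisation at each prime $p$. We can then loop the section $d$ times.

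*The case $p=2$, $\Gamma=\mathrm{Spin}$.* Stolz [St2] proved that $\hat\tau$ is a split surjection of 2-local spectra.

*The case $p=2$, $\Gamma=SO$.* The spectrum $MSO_{(2)}$ is an algebra over $H\mathbb Z_{(2)}$, so $\hat\tau$ is a map of $H\mathbb Z_{(2)}$-modules. It is surjective on mod 2 homology [Fü, Theorem 2.2]. The mod 2 homology of such a module is naturally a sum of shifts of its mod 2 homotopy, so $\hat\tau$ is surjective on mod 2 homotopy.

Applying the Bockstein, every element of order 2 in $\pi_*J$ lifts to an element of order 2. All torsion in $\pi_*J$ has order 2 [Wa2]. Thus $J_{(2)}$ is a sum of shifts of the modules $H\mathbb Z_{(2)}$ and $H\mathbb Z/2$, and each summand lifts. This gives a section.

*The case $p$ odd.* Localise everything at $p$. The spectrum $M\Gamma$ is a wedge of even suspensions of $BP$. By Wilson's theorem [Wi], the homology of $\Omega^\infty_0M\Gamma$ is free and concentrated in even degrees.

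The same holds for $\Omega^\infty J$. For $SO$, the two spaces are equal. For $\mathrm{Spin}$, we use a theorem of Conner and Floyd [CF]: the first symplectic Pontryagin class $BSp\to\Omega^\infty\Sigma^4MSp$, followed by $MSp\to M\mathrm{Spin}\to KO$, is up to sign the inclusion $BSp\subset\mathbb Z\times BSp$. Looping four times gives a section of $\Omega^\infty u$. So $\Omega^\infty J$ is a retract of $\Omega^\infty_0M\mathrm{Spin}$.

The homology of $BG$ is also free and even, so the source of $\hat\tau$ has homotopy only in even degrees. As $\hat\tau$ is surjective on homotopy groups, the same is true of its fibre. The obstructions to a section of $\Omega^\infty\hat\tau$ therefore lie in odd-degree cohomology groups of the simply connected space $\Omega^\infty J$. These groups vanish. ∎

**Proposition 5.3.** *Let $d\ge2n+6$ and $\dim B\le d-2n+2$. Every $x\in MT(d)^0(B)$ that maps to zero in $k^{-d}(B)$ is liftable.*

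*Proof.* Let $D$ be the total cofibre of $(*)$, that is, the cofibre of $P\to MT(d)$. Let $D^s$ be the total cofibre of the square obtained by replacing each $MT(m)$ with $\Sigma^{-m}M\Gamma$.

The cofibre of $D\to D^s$ is the cofibre of
$$\tau\colon Z(d-n)\wedge BG_+\to Z(d).$$
By Lemma 5.1 it is $(d-2n+3)$-connected. So the fibre of $D\to D^s$ is $(d-2n+2)$-connected, and $D^0(B)\to(D^s)^0(B)$ is injective.

By Lemma 5.2, the stabilisation of $x$ lies in the image of $\tau$. Hence $x$ maps to zero in $(D^s)^0(B)$, and therefore in $D^0(B)$. So $x$ comes from $P^0(B)$, and Proposition 4.2 applies. ∎

*Proof of Theorem A.* In the spin case $n=8$. By the family index theorem, the image of $[E]$ in $ko^{-d}(B)=KO^{-d}(B)$ is $\alpha(E)$. So if $\alpha(E)=\alpha(E')$, then $[E]-[E']$ is liftable by Proposition 5.3, and Proposition 3.1 applies. When $\alpha(E)=0$, take $E'=B\times S^d$. The necessity of $\alpha(E)=0$ is [Hi].

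In the non-spin case $n=4$ and $H^{-d}(B)=0$, so every class is liftable. Take $E'=B\times M$, and note that $\mathcal R^+(M)\ne\emptyset$ by [GL]. ∎

*Proof of Corollary B.* The class $f^*g$ is trivial exactly when $\mathcal R^+(E_f/S^{k+1})$ has a section through $g$. A fibre homotopy trivial bundle has a section through every point. In the spin case, the two components of the family index in $KO^{-d}(S^{k+1})=KO_d\oplus KO_{d+k+1}$ are $\alpha(M)=0$ and the $\alpha$-invariant of the total space. Now apply Theorem A. ∎

## 6. Proof of Theorem C

Clearly (2) implies (3). A concordance from $g$ to $f^*g$ gives a psc metric on $T_f$, so (3) implies (1), for either spin structure on $T_f$. We prove that (1) implies (2).

Take $\Gamma=\mathrm{Spin}$, and let $\rho\colon\pi_1MT(d)\to\Omega^{\rm Spin}_{d+1}$ be the stabilisation. For a spin bundle over $S^1$, the map $\rho$ sends the reduced part of its class to its total space, where $S^1$ has the bounding spin structure.

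We use the admissible splittings of [EW] as follows. Suppose a spin bundle splits fibrewise as $Y=Y_0\cup_NY_1$, with both inclusions of $N$ fibrewise 2-connected. Suppose $Y_0$ and $Y_1^{op}$ carry fibrewise right stable metrics whose boundary values are joined by a path of fibrewise psc metrics. The zigzag
$$\emptyset\xrightarrow{\ Y_0\ }N\xleftarrow{\ Y_1^{op}\ }\emptyset,$$
with this path inserted, is a family of loops in $|\mathcal P^r|$. Hence
$$[Y]-[Y_1^{op}\cup Y_1]\quad\text{is liftable.}\tag{$**$}$$

**Lemma 6.1.** *If $x\in\Omega^{\rm Spin}_{d+1}$ has $\alpha(x)=0$ and signature zero, then $x=\rho(y)$ for a liftable $y$.*

*Proof.* Let $H=P(Sp(2)\times Sp(1))$. By [EW, §4.1], $x$ is represented by an $\mathbb{HP}^2$-bundle $Y$ with structure group $H$ over a closed spin manifold $S$ of dimension $m=d-7$. Since $H$ is connected, the signature is multiplicative, so $S$ has signature zero.

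We claim that $S$ is spin bordant over $BH$ to a manifold that fibres over $S^1$. This is clear for $m\le1$.

It also holds when $S$ is an open book, with page $V$. Attach $V\times D^2$ to $S\times[0,1]$ along the neighbourhood $\partial V\times D^2$ of the binding. The resulting cobordism retracts to $S$ by mapping $V$ to a page, compatibly with the stable tangent bundles. So the spin structure and the $H$-bundle extend over it. Its other end fibres over $S^1$, with fibre the double of $V$.

The remaining cases reduce to this one, because $BH$ is simply connected.

* The group $\Omega_2^{\rm Spin}(BH)$ is generated by a torus and by 2-spheres, and $S^2$ is an open book.
* Every closed oriented 3-manifold is an open book, by Alexander's theorem.
* For $m\ge4$, first make $S$ simply connected by surgery. If $m\ge5$, it is then an open book, since its signature vanishes [Wn, Qu].
* If $m=4$, adding copies of $S^2\times S^2$ makes $S$ a connected sum of such copies [Wa3]. This is an open book.

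This proves the claim. So we may assume that $Y$ fibres over $S^1$, with fibres that are $\mathbb{HP}^2$-bundles with group $H$.

By [EW, §§3.3–3.4], $\mathbb{HP}^2$ is a union of two $H$-invariant disc bundles, of ranks 4 and 8. They carry invariant psc metrics whose boundary values are joined by a path of invariant psc metrics. Moreover, over any closed base, the associated connection metrics with small fibres are right stable.

Choose a fibrewise metric and connection on $S\to S^1$, and shrink the $\mathbb{HP}^2$ fibres uniformly. Then $(**)$ applies to $Y\to S^1$. Let $y$ be the reduced part of the resulting liftable class. Doubles bound, so $\rho(y)=x$. ∎

Now assume $\alpha(T_f)=0$. Mapping tori have signature zero, so Lemma 6.1 gives a liftable $y$ with $\rho(y)=[T_f]$.

**The case $d$ odd.** The cofibre sequences $MT(j)\to\Sigma^\infty B\mathrm{Spin}(j)_+\to MT(j-1)$ of [GMTW] give an exact sequence
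$$\mathbb Z/2\xrightarrow{\ \eta[S^d]\ }\pi_1MT(d)\to\pi_0MT(d+1)\xrightarrow{\ \chi\ }\mathbb Z.$$
They also show that the kernel of $\pi_0MT(d+1)\to\Omega^{\rm Spin}_{d+1}$ is generated by $[S^{d+1}]$. Since $\chi(S^{d+1})=2$, it follows that $\ker\rho$ is generated by $\eta[S^d]$.

Apply $(**)$ to $S^d=(S^2\times D^{d-2})\cup(D^3\times S^{d-3})$, using (S2). This shows that $[S^d]-[S^3\times S^{d-3}]$ is liftable. The second term is zero in $\pi_0MT(d)$, because $S^3\times D^{d-2}$ has a nowhere vanishing vector field transverse to its boundary. So $[S^d]$ is liftable. So is $\eta[S^d]$, because $\Omega|\mathcal P^r|\to\Omega|\mathcal C|$ is an infinite loop map.

Thus every element of $\rho^{-1}[T_f]$ is liftable, including the reduced class of the bundle $T_f\to S^1$. By Proposition 3.1, $\mathcal R^+(T_f/S^1)$ is fibre homotopy trivial. Its monodromy $f^*$ is therefore homotopic to the identity.

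**The case $d=2s$ even.** We use Frenck's functor [Fr]. It assigns to each bordism class of spin cobordisms $U\colon M_0\rightsquigarrow M_1$ between simply connected $d$-manifolds, $d\ge6$, a homotopy equivalence $\mathcal S(U)\colon\mathcal R^+(M_0)\to\mathcal R^+(M_1)$. Writing $\mathcal S_M(x)=\mathcal S(M\times[0,1]\sqcup x)$, it satisfies $f^*\simeq\mathcal S_M([T_f])$. By functoriality, $\mathcal S_M(x)$ and $\mathcal S_{M'}(x)$ are conjugate when $M$ and $M'$ are spin bordant.

Choose $M'$ spin bordant to $M$, with $M'\to B\mathrm{Spin}(d)$ $s$-connected and with sufficiently many connected summands $S^s\times S^s$. By [GR2], the classifying space of spin bundles with fibre $M'$ maps to a component of $\Omega^\infty MT(d)$ by an isomorphism on $H_1$. So $y$ is the reduced class of the mapping torus of a spin diffeomorphism $f'$ of $M'$.

Since $y$ is liftable, Proposition 3.1 gives $f'^*\simeq\mathrm{id}$. Since $[T_{f'}]=\rho(y)=[T_f]$, the map $f^*$ is conjugate to $f'^*$. Hence $f^*\simeq\mathrm{id}$. ∎
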